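\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{recollection}[equation]{Recollection}
\newtheorem{construction}[equation]{Construction}

\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\A{\mathbb{A}}\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\cZ{\mathcal{Z}}
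\def\fd{\mathfrak{d}}\def\fn{\mathfrak{n}}\def\e{\mathbf{e}}\def\eps{\varepsilon}
\def\RG{\mathrm{R}\Gamma}
\DeclareMathOperator{\DM}{DM}\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{The standard conjectures and deformations of finite-dimensional motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kimura and O'Sullivan conjectured that every Chow motive is finite-dimensional.
We prove that the Lefschetz standard conjecture forces finite-dimensionality to be invariant under smooth projective deformation over $\C$.
In particular, it implies the Kimura--O'Sullivan conjecture for all projective hyper-K\"ahler manifolds of known deformation type.
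\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Kim05}, Kimura called a Chow motive \emph{finite-dimensional} if it is the sum of a motive killed by an exterior power and a motive killed by a symmetric power.
He conjectured, as did O'Sullivan \cite{OSu05}, that all Chow motives have this property.
On a finite-dimensional motive every homologically trivial correspondence is nilpotent, so the conjecture turns identities in cohomology into identities in Chow groups.
It holds for motives built from curves, for surfaces with $p_g=0$ by the recent proof of Bloch's conjecture \cite{OAI26}, and on special loci of K3 surfaces (see, e.g., \cite{Gu26}).
It is open already for cubic fourfolds \cite[\S6]{MRS26}.\medskip

Finite-dimensionality follows from Voevodsky's nilpotence conjecture, or from the Bloch--Beilinson conjecture together with the standard conjectures \cite[Chapter 12]{And04}.
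Both hypotheses concern rational equivalence.
One would like to know how much follows from conjectures on cohomology classes alone.
Andr\'e \cite{And96} showed that, under the Lefschetz standard conjecture, a flat family of cohomology classes is algebraic as soon as one member is.
Voisin \cite{Voi13} passed from cohomology to Chow groups by spreading out cycles.
Her method needs control of the Chow groups of a fibre power of the universal family, which one has for low powers and for parameter spaces such as linear systems.
In a general family, finite-dimensionality passes from the very general fibre to the special ones, whereas the known examples are special fibres.

The aim of this paper is to go in the opposite direction, with no condition on the family.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Assume the Lefschetz standard conjecture over $\C$.
Let $\cX\to S$ be a smooth projective morphism onto a connected complex variety.
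If one fibre has a finite-dimensional Chow motive, then all fibres do.
\end{theorem}

\begin{corollary}[Corollary \ref{cor:HK}]
The Lefschetz standard conjecture, and hence the Hodge conjecture, implies that every projective hyper-K\"ahler manifold of type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}^n$, $\mathrm{OG6}$ or $\mathrm{OG10}$ has a finite-dimensional Chow motive.
\end{corollary}

Theorem \ref{intro:main} is deduced from a deformation principle for mixed motives.
Call a motive over $S$ \emph{smooth} if it lies in the thick subcategory generated by Tate twists of motives of smooth projective $S$-schemes.

\begin{theorem}[Theorem \ref{thm:principle}]\label{intro:principle}
Assume the Lefschetz standard conjecture over $\C$.
If a smooth motive over a connected complex variety vanishes at one closed point, then it vanishes at all closed points.
\end{theorem}

We stress two limitations.
The standard conjecture is applied to auxiliary varieties, so it is not enough to know it for the fibres.
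Moreover, we do not obtain the whole Kimura--O'Sullivan conjecture: Theorem \ref{intro:main} says nothing about rigid varieties.\medskip

The proof starts from the Hecke correspondence, which sends a quotient of a vector bundle on $\P^1$ to its kernel.
The fibres of this map are affine spaces.
A Gauss sum argument, modelled on Godement--Jacquet \cite{GJ72}, shows that all motives produced by the correspondence are acyclic after a quadratic twist.
On the other hand, Lafforgue's theorem \cite{Laf02} shows that their realizations contain the symmetric powers of any irreducible local system of geometric origin.
Here we use the averaging operators of Frenkel--Gaitsgory--Vilonen \cite{FGV02}, and their idea of deducing geometric statements from \cite{Laf02}.
The standard conjecture makes the containment motivic.
The outcome, Theorem \ref{thm:vanishing}, is a motivic counterpart of Deligne's vanishing theorem \cite[Appendix]{Dri83}, and it remains valid after taking nearby cycles.

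The last point is what allows us to deform.
Following an idea of Ayoub \cite{Ayo07b}, we build every smooth motive from nearby cycles of finite-dimensional ones.
Theorem \ref{thm:vanishing} then shows that, in any $\mathbb{Z}/2$-graded realization, a section of one of these building blocks is determined by its value at a point.
From this we construct a parallel transport between fibres.

\subsection{Linear overview}
Section \ref{sec:motives} collects what we need on motives and isolates the main use of the standard conjecture.
In Section \ref{sec:Hecke} we prove the vanishing theorem, and in Section \ref{sec:covers} we apply it to double covers and their degenerations.
Section \ref{sec:main} contains the proofs of Theorems \ref{intro:main} and \ref{intro:principle}, and Section \ref{sec:HK} treats hyper-K\"ahler manifolds.
The automorphic input is proved in Appendix \ref{app}.

\subsection*{Notations}
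\begin{itemize}
\item Outside Appendix \ref{app}, all fields have characteristic $0$. We put $\Lambda=\overline{\mathbb{Q}}_\ell$.
\item $\DM(Y)$ is the $\infty$-category of \'etale motives over $Y$ with coefficients in $\Lambda$, with unit $\one$, and $\DM_c(Y)$ is its constructible part \cite{Ayo14,CD16}. The six operations extend to Artin stacks \cite[Appendix A]{Kha19}.
\item For $p\colon Y\to S$ we put $h(Y/S)=p_*\one$. Over a field we write $\RG$ and $\RG_c$ for $p_*$ and $p_!$.
\item $M_y$ is the stalk of $M$ at a geometric point $y$. A motive is zero if all these stalks are.
\item $\cR$ is the $\ell$-adic realization. It commutes with the six operations \cite{Ayo14,CD16}.
\item $\cL$ is the anti-invariant part of the direct image of $\one$ under the squaring map of $\A^1$. It has rank one on $\mathbb{G}_m$, vanishes at $0$, and satisfies $\RG_c(\A^1,\cL)=0$.
\end{itemize}

\section{Motives}\label{sec:motives}

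\subsection{Parity}

\begin{recollection}[{\cite{Kim05}, \cite[\S9]{AK02}}]\label{rec:parity}
A dualizable motive $M$ is \emph{even} if $\bigwedge^NM=0$ for some $N$, and \emph{odd} if $\Sym^NM=0$ for some $N$.
We say that it has \emph{parity} $w$ if it is even or odd according as $w$ is.
Over a field, one can then take for $N$ any integer larger than $\dim\cR M$, and every endomorphism of $M$ with zero realization is nilpotent.
Parity is preserved by sums, summands, duals and Tate twists.
It is additive under tensor products, and it is changed by the shift $[1]$.
\end{recollection}

\subsection{Weights and the standard conjecture}

\begin{assumption}\label{ass}
From now on, homological and numerical equivalence agree on smooth projective complex varieties.
\end{assumption}

This is equivalent to the Lefschetz standard conjecture for all such varieties, and it implies that the K\"unneth projectors are algebraic \cite[Chapter 5]{And04}.
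It passes to every algebraically closed field of characteristic $0$, and to coefficients in $\Lambda$.

\begin{recollection}[\cite{Heb11,Bon14}]\label{rec:weights}
Let $S$ be a variety over an algebraically closed field $K$.
The category $\DM_c(S)$ carries a bounded weight structure.
Its heart $\Chow(S)$ consists of the summands of sums of objects $h(Y/S)(n)[2n]$, with $Y$ smooth over $K$ and projective over $S$.
The heart generates $\DM_c(S)$.
For $A,A'\in\Chow(S)$, the motive $\RG(S,\mathcal{H}om(A,A'))$ has weights $\geq0$, and $\cR A$ is a sum of shifted simple perverse sheaves \cite{BBD82}.
If $M\in\DM_c(K)$ has weights $\geq1$, then $H^0(\cR M)$ has weights $\geq 1$ as a Galois module over a finitely generated field of definition \cite{Del80}.
\end{recollection}

\begin{lemma}\label{lem:D}
Let $A,\cK\in\Chow(S)$, $s\in S(K)$ and $x\in\End(A)$.
Suppose that there are morphisms $a\colon\cR A\to\cR\cK[i]$ and $b\colon\cR\cK[i]\to\cR A$ with $\tr(xba)_s\neq0$.
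Then there are $C\in\Chow(K)$ and $\theta\in\End(A)$, factoring through $C\otimes\cK$, with $\tr(x\theta)_s\neq0$.
\end{lemma}

\begin{proof}
Put $H_1=\RG(S,\mathcal{H}om(A,\cK))$ and $H_2=\RG(S,\mathcal{H}om(\cK,A))$.
Composing, multiplying by $x$ and taking the trace at $s$ gives a morphism $t\colon H_1\otimes H_2\to\one$.
By hypothesis $\cR t\neq0$.
Choose weight decompositions $C_j\to H_j$, with $C_j\in\Chow(K)$ and cone of weights $\geq1$.
The cone of $C_1\otimes C_2\to H_1\otimes H_2$ also has weights $\geq1$.
Since $\cR t$ is Galois equivariant, it is therefore nonzero on $C_1\otimes C_2$.
By Assumption \ref{ass}, there is $z\colon\one\to C_1\otimes C_2$ with $tz\neq0$.
Take for $\theta$ the composite $A\xrightarrow{z}C_1\otimes C_2\otimes A\to C_2\otimes\cK\to A$.
\end{proof}

\subsection{Nearby cycles}

Let $k$ be algebraically closed, let $R=k[[\eps]]$, and let $K=\bigcup_mk((\eps^{1/m}))$.
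We replace $R$ by a finite extension whenever this is convenient.

\begin{recollection}[{\cite[Chapter 3]{Ayo07a}, \cite[\S\S10--11]{Ayo14}}]\label{rec:Psi}
For $Y$ of finite type over $R$, there is a lax symmetric monoidal functor $\Psi\colon\DM_c(Y_K)\to\DM_c(Y_k)$.
It commutes with smooth pullback, proper pushforward, exterior products and $\cR$.
It is the identity on motives pulled back from $k$.
Since it commutes with smooth pullback, it extends to Artin stacks.
If $Y$ is strictly semistable and $Y_k$ has no triple points, then $\Psi\one$ is $\one$ off the double locus, and is an extension of $\one(-1)[-1]$ by $\one$ on it.
\end{recollection}

\begin{lemma}\label{lem:trace}
Let $B$ be of finite type over $R$, and let $B'\subset B_K$ be closed and irreducible, with closure meeting $B_k$.
Let $G$ be a constructible $\ell$-adic complex supported on $B'$.
Then there are $e_0\in B(k)$ and $m\geq1$ such that
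\[
\tr(\Psi y)_{e_0}=m\tr y_e
\]
for all $y\in\End(G)$ and general $e\in B'(K)$.
\end{lemma}

\begin{proof}
The function $\tr y_e$ is constant on a dense open $B^\circ\subset B'$ where $G$ is lisse.
After extending $R$, the normalization of the closure of $B'$ is smooth over $R$ at the generic points of its special fibre.
Take $e_0$ general in a component of the special fibre of this closure.
For dimension reasons, $e_0$ is not in the closure of $B'\setminus B^\circ$.
Its preimages in the normalization, say $m$ in number, are smooth points.
The geometric Milnor fibre at each of them is acyclic and simply connected, so each contributes one generic stalk of $G$ to $(\Psi G)_{e_0}$.
\end{proof}

\section{Hecke correspondences}\label{sec:Hecke}

In this section $\fd\subset\P^1_R$ is an effective relative Cartier divisor which contains the section $\infty$ and is disjoint from the section $0$.
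We put $U=\P^1_R\setminus\fd$.

\subsection{Bundles with level structure}

\begin{notation}
Let $\Sigma^N=\Sym^NU$.
For a lisse sheaf $V$ on $U_K$, let $V^{(N)}$ be the $S_N$-invariant part of the direct image of $V^{\boxtimes N}$ on $\Sigma^N_K$.
Then $V^{(N)}[N]$ is the intermediate extension of its restriction to the reduced divisors.
It is simple if $V$ is irreducible, and semisimple if $V$ is.
Let $\cL_N$ be the pullback of $\cL$ along $\sum[t_i]\mapsto\prod t_i$, and put
\[
\Phi(M)=\RG_c(\Sigma^N_k,M\otimes\cL_N)\qquad\text{for }M\in\DM(\Sigma^N_k).
\]
\end{notation}

\begin{construction}\label{constr:Hecke}
Fix $n,N\geq1$, and put $\fn=n\fd$ and $c=n\deg\fn$.
Let $\Bun$ be the stack over $R$ of rank $n$ bundles on $\P^1$ trivialized along $\fn$.
Let $\Bun^m$ be the open substack of bundles $\bigoplus\cO(a_i)$ with all $|a_i|\leq m$.
Let $B\to\Bun^c$ be the smooth scheme which parametrizes $E\in\Bun^c$ together with a basis of $H^0(E(c))$.

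Let $Q\to B$ be the Quot scheme of subsheaves $E'\subset E$ such that $E/E'$ has length $N$ and is supported on $U$.
There are morphisms
\[
\Bun^{c+N}\xleftarrow{\ \rho\ }Q\xrightarrow{\ \pi\ }\Sigma^N\times B ,
\]
where $\rho$ remembers $E'$, and $\pi$ remembers the divisor of $E/E'$ and the point of $B$.
The morphism $\pi$ is projective.
The morphism $\rho$ is smooth, because $E^\vee\subset E'^\vee$ varies in a smooth Quot scheme and $B\to\Bun$ is smooth.
\end{construction}

The next statement does not depend on Assumption \ref{ass}. It is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:automorphic}
Let $f\colon\cY\to U_K$ be smooth and projective, and let $V$ be an irreducible summand of $R^wf_*\Lambda$ of rank $n$.
For every $N$ there are $\cG\in\DM(\Bun_K^{c+N})$ and a simple perverse sheaf $G$ on $B_K$ such that:
\begin{enumerate}
\item $\rho^*\cG\in\Chow(Q_K)$;
\item a shift of $V^{(N)}\boxtimes G$ is a direct summand of $\cR\pi_*\rho^*\cG$;
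\item the closure of the support of $G$ meets $B_k$.
\end{enumerate}
\end{proposition}

\subsection{Acyclic motives}

\begin{lemma}\label{lem:Gauss}
Over an algebraically closed field, let $W\subset\Mat_n$ be a linear subspace whose orthogonal $W^\perp$ for the trace pairing consists of singular matrices.
Then $\RG_c(\varphi_0+W,\det^*\cL)=0$ for every $\varphi_0\in\Mat_n$.
\end{lemma}

\begin{proof}
Let $\xi$ be a singular matrix and $\gamma$ a scalar.
In suitable bases, $\tr(\xi\varphi)$ does not involve the first column of $\varphi$.
Scaling that column gives a free action of $\mathbb{G}_m$ on $\{\tr(\xi\varphi)=\gamma\}\cap\GL_n$, and $\det^*\cL$ restricts to $\cL$ on each orbit.
Hence
\begin{equation}\label{eq:hyperplane}
\RG_c(\{\tr(\xi\varphi)=\gamma\},{\det}^*\cL)=0 .
\end{equation}
With $\xi=0$, this settles the case $W=\Mat_n$.
Otherwise put $m=\dim W^\perp$ and
\[
I=\{(\varphi,[\xi])\in\Mat_n\times\P(W^\perp) : \tr\xi(\varphi-\varphi_0)=0\}.
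\]
Projecting to $\P(W^\perp)$ and using \eqref{eq:hyperplane}, we get $\RG_c(I,\det^*\cL)=0$.
The projection $q\colon I\to\Mat_n$ has fibre $\P^{m-1}$ over $\varphi_0+W$, and $\P^{m-2}$ elsewhere.
So the cone of the map $\bigoplus_{i=0}^{m-2}\one(-i)[-2i]\to q_*\one$ given by powers of the hyperplane class is a shifted twist of the unit of $\varphi_0+W$.
We conclude by tensoring with $\det^*\cL$ and applying $\RG_c$.
\end{proof}

\begin{proposition}\label{prop:acyclic}
Assume that $N>n(\deg\fn-1)$.
For all $\cG_0\in\DM(\Bun_k^{c+N})$ and $e_0\in B(k)$, the restriction of $\pi_*\rho^*\cG_0$ to $\Sigma^N_k\times\{e_0\}$ is killed by $\Phi$.
\end{proposition}

\begin{proof}
Let $E$ be the bundle given by $e_0$, and restrict $\rho$ and $\pi$ to the fibre $Q_{e_0}$.
By the projection formula, it is enough to show that $\rho_!\pi^*\cL_N=0$.
We check this at a geometric point $E'$.

The fibre of $\rho$ is the space of maps $\varphi\colon E'\to E$ compatible with the trivializations along $\fn$, since such maps are automatically injective.
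If it is not empty, it is an affine space under $\Hom(E',E(-\fn))$.
The section $\det\varphi$ of $\cO(N)$ has a fixed nonzero value at $\infty$.
Hence $\pi^*\cL_N$ is the pullback of $\det^*\cL$ under $\varphi\mapsto\varphi(0)$.

Let $W$ be the image of $\Hom(E',E(-\fn))$ under evaluation at $0$.
By Serre duality, $W^\perp$ consists of the residues at $0$ of the maps $E\to E'\otimes\Omega^1(\fn+[0])$.
The determinant of such a map is a section of a line bundle of degree $n(\deg\fn-1)-N<0$, so it vanishes.
Thus Lemma \ref{lem:Gauss} applies.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{thm:vanishing}
Let $\cY\to U_K$ be smooth and projective.
Let $\cW$ be a summand of $h(\cY/U_K)$ with $\cR\cW=V[-w]$ for a lisse sheaf $V$.
If all stalks of $\Psi\cW$ have parity $w$, then $\RG_c(U_k,\Psi\cW\otimes\cL)$ has parity $w+1$.
\end{theorem}

\begin{proof}
Write $V=V_1\oplus\dots\oplus V_r$ with $V_j$ irreducible of rank $n_j$.
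Fix $N$ with $N/r>n_j^2\deg\fd$ for all $j$.
Let $\cW^{(m)}\in\Chow(\Sigma^m_K)$ be the summand of the direct image of $\cW^{\boxtimes m}$ on which $S_m$ acts by $\mathrm{sgn}^w$.
Its realization is $V^{(m)}[-mw]$.
Put $\cV=\cW^{(N)}$.
By the K\"unneth formula, $\Phi(\Psi\cV)$ is the $N$-th symmetric power ($w$ even) or exterior power ($w$ odd) of the motive in the statement.
We must show that it is zero.

The stalks of $\Psi\cV$ have parity $Nw$.
By Recollection \ref{rec:parity}, any $\tau\in\End(\Psi\cV)$ with $\cR\tau=1$ is invertible.
It is therefore enough to find such a $\tau$ with $\Phi(\tau)=0$.
Let $\mathsf{E}\subset\End(\cR\cV)$ be the image of $\End(\cV)$.
Let $\mathsf{I}\subset\mathsf{E}$ be the subspace of those $y$ for which $\Psi y=\cR\tau$ for some $\tau$ with $\Phi(\tau)=0$.
Fix a reduced divisor $D\in\Sigma^N(K)$.
We claim that for every nonzero $x\in\mathsf{E}$ there is $y\in\mathsf{I}$ with $\tr(xy)_D\neq0$.
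Since $\mathsf{E}$ has finite dimension, the claim gives $\mathsf{I}=\mathsf{E}\ni1$, and the theorem follows.

As $V^{(N)}$ is semisimple, there is a simple summand $P$, with maps $i$ into and $p$ out of $V^{(N)}$, such that $pxi=1_P$.
Let $\mathrm{add}$ denote addition of divisors.
We have
\[
V^{(N)}=\bigoplus_{N_1+\dots+N_r=N}\mathrm{add}_*\bigl(V_1^{(N_1)}\boxtimes\dots\boxtimes V_r^{(N_r)}\bigr).
\]
So $P$ is a summand of $\mathrm{add}_*(V_j^{(N')}\boxtimes V^{(N-N')})$ for some $j$ and some $N'\geq N/r$.
Apply Proposition \ref{prop:automorphic} to $V_j$ and $N'$, and put
\[
\cK=\mathrm{add}_*\bigl(\pi_*\rho^*\cG\boxtimes\cW^{(N-N')}\bigr)\in\Chow(\Sigma^N_K\times B_K).
\]
Then a shift of $P\boxtimes G$ is a summand of $\cR\cK$.
Moreover $\Psi\pi_*\rho^*\cG=\pi_*\rho^*\Psi\cG$.
Proposition \ref{prop:acyclic} and the K\"unneth formula give
\begin{equation}\label{eq:Kacyclic}
\Phi\bigl((\Psi\cK)|_{\Sigma^N_k\times\{e_0\}}\bigr)=0\qquad\text{for all }e_0\in B(k).
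\end{equation}

Let $B'$ be the support of $G$.
A shift of $G$ is a summand of the realization of $\cK|_{\{D\}\times B'}$.
By Recollection \ref{rec:weights}, a shift of $G$ is then a summand of $\cR\cA$ for some $\cA\in\Chow(B')\subset\Chow(B_K)$.
Let $e\in B'(K)$ be general.
Passing through $P\boxtimes G$ by means of $p$ and $i$, we get maps $a,b$ between $\cR(\cV\boxtimes\cA)$ and a shift of $\cR\cK$ such that
\[
\tr\bigl((x\boxtimes1)ba\bigr)_{(D,e)}=\pm\dim P_D\cdot\dim G_e\neq0 .
\]
Lemma \ref{lem:D} yields $\theta\in\End(\cV\boxtimes\cA)$, factoring through some $C\otimes\cK$, with $\tr((x\boxtimes1)\theta)_{(D,e)}\neq0$.
Let $y\in\mathsf{E}$ be the realization of the partial trace of $\theta$ over $\cA_e$.
Then $\tr(xy)_D\neq0$.

It remains to see that $y\in\mathsf{I}$.
Choose $e_0$ and $m$ for $\cR\cA$ as in Lemma \ref{lem:trace}.
Let $\tau\in\End(\Psi\cV)$ be the partial trace of $\Psi\theta$ over $(\Psi\cA)_{e_0}$.
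By \eqref{eq:Kacyclic}, we have $\Phi(\tau)=0$.
Let $\sum x_\alpha\otimes y_\alpha$ be the K\"unneth component of $\cR\theta$ in $\End(\cR\cV)\otimes\End(\cR\cA)$.
The other components have zero partial trace for degree reasons.
Hence
\[
\cR\tau=\sum\tr(\Psi y_\alpha)_{e_0}\,\Psi x_\alpha=m\sum\tr(y_\alpha)_e\,\Psi x_\alpha=m\,\Psi y .\qedhere
\]
\end{proof}

\section{Double covers}\label{sec:covers}

\subsection{The anti-invariant motive}

\begin{notation}
Let $X$ be smooth and projective of pure dimension $d$ over an algebraically closed field.
Let $L$ be the square of a very ample line bundle, and let $s\in H^0(L^2)$ have smooth divisor $\Delta$.
We write $\widetilde X\to X$ for the double cover $z^2=s$, and $\cL_s$ for the anti-invariant part of the direct image of $\one$.
We put $T(X,s)=\RG(X,\cL_s)$.
The motive $\cL_s$ is both the $!$- and the $*$-extension of its restriction to the affine variety $X\setminus\Delta$.
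Hence $\cR T(X,s)$ is concentrated in degree $d$.
We write $\e_N$ for the antisymmetrizer on $N$ factors if $d$ is even, and for the symmetrizer if $d$ is odd.
\end{notation}

\begin{lemma}\label{lem:formal}
Let $g\colon A'\to T$ and $r\colon T\to A$ be morphisms of motives.
Write $g_i$ and $r_i$ for their action on the $i$-th factor of $T^{\otimes N}$.
Suppose that $\e_N=\sum u_ir_i=\sum g_iv_i$ on $T^{\otimes N}$ for some $u_i,v_i$, and that $\e_N(rg)^{\otimes N}=0$.
Then $\e_{3N}=0$ on $T^{\otimes3N}$.
\end{lemma}

\begin{proof}
Put $\e=\e_{3N}$.
For a set $I$ of indices, let $r_I$, $g_I$, $\e_I$ act on the factors in $I$.
If $J$ is disjoint from $I$ and $|J|=N$, then $r_I\e=\e_Jr_I\e$ factors through the maps $r_{I\cup\{j\}}\e$ with $j\in J$.
By induction, $\e$ factors through the maps $r_I\e$ with $|I|=2N$.
Dually, it factors through the maps $\e g_{I'}$ with $|I'|=2N$.
Since $\e=\e^2$, it is enough to show that $r_I\e g_{I'}=0$.

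The permutations $\sigma$ with a given value $J=\sigma(I')$ are stable under left multiplication by $S_{I\cap J}$.
So $r_I\e g_{I'}$ is a combination of maps $r_I\e_{I\cap J}g_J\sigma$.
These vanish because $|I\cap J|\geq N$.
\end{proof}

\begin{proposition}\label{prop:T}
The motive $T=T(X,s)$ has parity $d$.
\end{proposition}

\begin{proof}
We argue by induction on $d$, over all algebraically closed fields at once.
The case $d=0$ is clear, and we may take $X$ connected.

\emph{Step 1: two pencils.}
The sections of $L^2$ singular at a point $x$ define an immersion of $X\setminus\{x\}$.
By Bertini's theorem, the singular sections therefore form an irreducible hypersurface $X^\vee\subset H^0(L^2)$, and two general elements of $X^\vee$ meet transversally.
The projection $X^\vee\to H^0(L^2)/\langle s\rangle$ is finite and surjective, since $s\notin X^\vee$.
Hence two general pencils $\langle s,s_1\rangle$ and $\langle s,s_2\rangle$ have the following properties.
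Their base loci are smooth and meet transversally in $\Delta$, and every singular member of the first meets every singular member of the second transversally.
We may take $s_1$ and $s_2$ themselves singular.
Let $F_j$ be the union of the singular members of the $j$-th pencil.

\emph{Step 2: the complements of the $F_j$.}
Let $U\subset\A^1$ be the set of $t$ for which $Y_t=\{s=ts_1\}$ is smooth.
It contains $0$.
The motives $T(Y_t,s_1)$ are the stalks of a summand $\cW$ of the motive of a smooth projective $U$-scheme, and they have parity $d-1$ by induction.
Since $s=ts_1$ on $Y_t$, we have
\[
\RG_c(X\setminus F_1,\cL_s)=\RG_c(U,\cW\otimes\cL).
\]
This has parity $d$, by Theorem \ref{thm:vanishing} applied to data constant over $R$.
The same holds for $F_2$ and, by duality, for $\RG(X\setminus F_j,\cL_s)$.

Let $\widetilde F_j\subset\widetilde X$ be the preimage of $F_j$, and let $F_j'$ be a resolution of it.
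For $N$ large, the cycle on $\widetilde X^N\times\widetilde X^N$ which represents $\e_N\in\End(T^{\otimes N})$ vanishes on $\widetilde X^N\times(\widetilde X\setminus\widetilde F_2)^N$.
The localization sequence for Chow groups then gives $\e_N=\sum g_iv_i$, where $g\colon h(F_2')(-1)[-2]\to T$ is the Gysin map.
Using $F_1$ and transposing, we get $\e_N=\sum u_ir_i$, where $r\colon T\to h(F_1')$ is the restriction.

\emph{Step 3: the composite $rg$.}
Let $\iota_j$ be the inclusion of $F_j$.
The map $rg$ factors through $\RG(F_1,\iota_1^*\iota_{2*}\iota_2^!\cL_s)$.
Distinct members of one pencil meet only inside $\Delta$, where the stalks and costalks of $\cL_s$ vanish.
Each singular member $Y'$ of the second pencil is smooth and transverse to $\Delta$ near $F_1$.
By purity, the motive above is therefore
\[
\bigoplus_{Y\subset F_1,\ Y'\subset F_2}T(Y\cap Y',s)(-1)[-2].
\]
It has parity $d$ by induction, so $\e_N(rg)^{\otimes N}=0$ for $N$ large.
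We conclude by Lemma \ref{lem:formal}.
\end{proof}

\subsection{Limit motives}

In this paragraph $k=\C$, and $U\subset\A^1_\C$ is a nonempty open subset.

\begin{construction}\label{constr:limit}
Let $\cX\to U$ be smooth and projective of relative dimension $d$, and let $L$ be the square of a relatively very ample line bundle.
Let $\alpha\in H^0(L)$ and $s'\in H^0(L^2)$ be such that $A=\{\alpha=0\}$ and $A'=\{\alpha=s'=0\}$ are smooth over $U$, of codimensions $1$ and $2$.
Consider the double cover
\[
\cY=\{z^2=\alpha^2+\eps s'\}\longrightarrow\cX_R .
\]
Near its special fibre, $\cY$ is \'etale locally the product of $U$ with an $R$-scheme.
Indeed, up to smooth factors the local models are $\operatorname{Spec}R$, $\{uv=\eps\}$ and $\{uv=\eps y\}$.
These have smooth generic fibres.
So there is a relative divisor $\fd\subset\P^1_R$, whose special fibre has complement $U$, such that $\cY_K$ is smooth over $\P^1_K\setminus\fd$.
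Let $\cT$ be the anti-invariant part of its relative motive.
\end{construction}

\begin{definition}
A \emph{limit motive} on $U$ is a tensor product of Tate twists $\one(n)$ and of objects $\Psi\cT[d]$ as in Construction \ref{constr:limit}.
\end{definition}

\begin{lemma}\label{lem:limit}
Limit motives are dualizable and even, and their duals are limit motives.
Each of them is a Tate twist of $\Psi\cW[w]$, where $\cW$ is a summand of the motive of a smooth projective family and $\cR\cW$ is concentrated in degree $w$.
\end{lemma}

\begin{proof}
Consider a fibre product over $U_R$ of schemes $\cY_i$ as above.
By the local description, smooth base change and the K\"unneth formula for $\Psi$, its nearby cycles are the tensor product of those of the factors.
Pushing forward gives $\bigotimes\Psi\cT_i\simeq\Psi(\bigotimes\cT_i)$.
Thus $\Psi$ is monoidal on these objects.
Now $\cT^\vee=\cT(d)[2d]$, and $\cT[d]$ is even by Proposition \ref{prop:T}.
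\end{proof}

\begin{lemma}\label{lem:generation}
Let $Z$ be a smooth motive over $U$, and fix finitely many points of $U$.
After shrinking $U$ around them, $Z$ lies in the thick subcategory generated by finitely many limit motives.
In particular, $\DM_c(\C)$ is generated by even objects.
\end{lemma}

\begin{proof}
We may take $Z=h(\cX/U)$, and we argue by induction on $d$.
By Bertini's theorem, $\alpha$ and $s'$ exist near the given points.
Let $\mathcal{D}$ be the thick subcategory generated by the twists of $h(A/U)$ and $h(A'/U)$.

The special fibre of $\cY$ consists of two copies of $\cX$ glued along $A$.
Blowing up one of them gives a strictly semistable model, with components $\cX$ and $\mathrm{Bl}_{A'}\cX$ meeting along $A$.
Let $p\colon\cX\setminus A\to U$ be the projection.
By Recollection \ref{rec:Psi}, the natural map from $(p_!\one)^{\oplus2}$ to the nearby cycles of the relative motive of $\cY_K$ has cone in $\mathcal{D}$.
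Its anti-invariant part is a map $p_!\one\to\Psi\cT$ with cone in $\mathcal{D}$.
The cone of $p_!\one\to h(\cX/U)$ is in $\mathcal{D}$ as well, and the first claim follows.
For the second, take a stalk of a constant family.
\end{proof}

\section{The main result}\label{sec:main}

\subsection{Fibre functors}

We now replace $\cR$ by a family of realizations which is large enough to detect vanishing.
Splitting algebras go back to Deligne \cite{Del90} and O'Sullivan \cite{OSu05}.
The passage to fields follows \cite{Mat17,BSY22}.

\begin{recollection}[\cite{Iwa18}]\label{rec:split}
Let $\mathcal{C}$ be a $\Lambda$-linear presentably symmetric monoidal stable $\infty$-category.
Let $W\in\mathcal{C}$ be such that $\bigwedge^{n+1}W=0$ and $\bigwedge^nW$ is invertible.
Then there is a unique colimit-preserving symmetric monoidal functor $\mathrm{QCoh}(B\GL_n)\to\mathcal{C}$ sending the standard representation to $W$.
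The image $\cO_W$ of the regular representation is a commutative algebra.
It has $\one$ as a direct summand, it satisfies $W\otimes\cO_W\simeq\cO_W^{\oplus n}$, and it is a direct sum of summands of tensor products of copies of $W$ and $W^\vee$.
By Recollection \ref{rec:parity}, this applies to every even motive of constant rank $n$.
\end{recollection}

\begin{definition}
A \emph{fibre functor} is a colimit-preserving $\Lambda$-linear symmetric monoidal functor $\omega\colon\DM(\C)\to\Mod_F$.
Here $F$ is an $E_\infty$-algebra over $\Lambda$ with $\pi_*F=F_0[\beta^{\pm1}]$, where $F_0$ is a field and $|\beta|=2$.
\end{definition}

A fibre functor sends an even (respectively, odd) motive to a module whose homotopy is in even (respectively, odd) degrees.

\begin{lemma}\label{lem:enough}
Let $M\in\DM_c(\C)$ and $\nu\in\End(M)$.
If $\omega(\nu)$ is nilpotent for every fibre functor $\omega$, then $\nu$ is nilpotent.
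In particular, $M=0$ if $\omega(M)=0$ for all $\omega$.
\end{lemma}

\begin{proof}
Suppose that $\nu$ is not nilpotent.
Let $\cO$ be the tensor product of the algebras $\cO_W$, for $W$ in a set of even generators (Lemma \ref{lem:generation}).
The category $\Mod_\cO$ is generated by its compact unit, so it is equivalent to $\Mod_F$ for some $E_\infty$-algebra $F$.
The image of $\nu$ is not nilpotent, since $M$ is compact and the unit of each finite tensor product splits.
Equivalently, $M[\nu^{-1}]$ has nonzero image.

This property survives adjoining $\beta^{\pm1}$ to $F$, and it survives filtered colimits.
If $x$ is an odd class, it survives $F\to F\otimes_{\Lambda[x]}\Lambda$, because the free algebra $\Lambda[x]$ is an extension of two shifts of $\Lambda$.
If $x\in\pi_0F$, it survives at least one of $F\to F[x^{-1}]$ and $F\to F\otimes_{\Lambda[x]}\Lambda$.
Iterating transfinitely, we reach a nonzero algebra in which odd classes vanish and every even class is zero or invertible.
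\end{proof}

\subsection{Parallel transport}

In this paragraph we fix a fibre functor $\omega$ and an open subset $U\subset\A^1_\C$.
An \emph{even class} of a motive $M$ is an element of $\pi_{2*}\omega(M)$.

\begin{proposition}\label{prop:injective}
Let $W$ be a limit motive on $U$, and let $a,u\in U(\C)$ be distinct.
Then $\RG(U\setminus\{u\},W)\to W_a$ is injective on even classes.
\end{proposition}

\begin{proof}
Let $k$ be the algebraic closure of $\C((\delta))$.
Use $z=(t-a)/(t-a-\delta)$ as a coordinate on $\P^1_k$, and write $\cL_z$ for $z^*\cL$ extended by zero.
Apply Theorem \ref{thm:vanishing} and Lemma \ref{lem:limit} to the data defining $W^\vee$, after base change to $k$.
We find that $\RG_c(U_k,W^\vee\otimes\cL_z)$ is odd.

Now take nearby cycles $\Psi_\delta$ with respect to $\delta$.
Away from $a$, the double cover defining $\cL_z$ is \'etale over $\C[[\delta]]$, and it splits on the special fibre.
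Near $a$, the motive $W^\vee$ is dualizable and independent of $\delta$.
Hence $\Psi_\delta$ takes our odd motive to $\RG_c(U,W^\vee\otimes\Psi_\delta\cL_z)$, which is therefore odd.

Let $i$ and $j$ be the inclusions of $a$ and of its complement.
We have $j^*\Psi_\delta\cL_z=\one$.
Since $\RG(\P^1_k,\cL_z)=0$, the stalk at $a$ is $\RG_c(\A^1,\one)[1]$.
So there is a triangle
\[
j_!\one\to\Psi_\delta\cL_z\to i_*\one(-1)[-1].
\]
Tensor it with $W^\vee$, apply $\RG_c$ and dualize.
We get a morphism $\RG(U\setminus\{a\},W)\to W_a$ with odd fibre, induced by a morphism $j_*\one\to i_*\one$.
The composite $\one\to j_*\one\to i_*\one$ is a scalar multiple of the restriction.
Consequently:
\begin{equation}\label{eq:dies}
\text{an even class of $\RG(U,W)$ which vanishes at $a$ vanishes on $U\setminus\{a\}$.}
\end{equation}

The cone of $\RG(U,W)\to\RG(U\setminus\{u\},W)$ is $W_u(-1)[-1]$, which is odd.
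So every even class on $U\setminus\{u\}$ extends to a class $f$ on $U$.
If $f$ vanishes at $a$, it vanishes at $u$ by \eqref{eq:dies}.
It then vanishes on $U\setminus\{u\}$, by \eqref{eq:dies} applied to $u$.
\end{proof}

\begin{proposition}\label{prop:transport}
Let $Z$ be a smooth motive over $U$, and let $a,b\in U(\C)$.
Then $\omega(Z_a)=0$ if and only if $\omega(Z_b)=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:generation}, we may assume that $Z$ lies in the thick subcategory generated by a finite sum $W$ of limit motives, of rank $n$.
Remove from $U$ one more point, distinct from $a$ and $b$.
Put
\[
A=\omega\RG(U,\cO_W),\qquad A_a=\omega((\cO_W)_a),\qquad P=\omega\RG(U,Z\otimes\cO_W),
\]
and define $A_b$ likewise.
The module $Z\otimes\cO_W$ lies in the thick subcategory generated by $\cO_W$.
Hence
\[
P\otimes_AA_a\simeq\omega(Z_a)\otimes_FA_a ,
\]
and similarly at $b$.
Thus $\omega(Z_a)$ and $\omega(Z_b)$ become isomorphic over $A_a\otimes_AA_b$, and it is enough to show that this algebra is not zero.

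Since $\omega(W_a)\simeq F^n$, we have $A_a\simeq F\otimes\cO(\GL_n)$.
So $\pi_*A_a$ is a domain concentrated in even degrees, and so is $\pi_*A_b$.
The motive $\cO_W$ is a direct sum of summands of limit motives.
By Proposition \ref{prop:injective}, $\pi_{2*}A$ therefore injects into both $\pi_*A_a$ and $\pi_*A_b$.
In particular it is a domain, and the product of two odd classes of $A$ is zero.

Invert the nonzero homogeneous elements of $\pi_{2*}A$, and denote the localizations by a prime.
Then $A_a'$ and $A_b'$ are nonzero and even.
Moreover $\pi_*A'=\kappa\oplus J$, where $\kappa$ is an even graded field and $J$ is an odd ideal of square zero.
The reduced bar complex has zero differential, so
\[
\mathrm{Tor}_m^{\pi_*A'}(\pi_*A'_a,\pi_*A'_b)=\pi_*A'_a\otimes_\kappa J^{\otimes m}\otimes_\kappa\pi_*A'_b .
\]
This group lies in even total degree for every $m$.
Hence the K\"unneth spectral sequence degenerates, and the term $m=0$ shows that $A'_a\otimes_{A'}A'_b\neq0$.
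\end{proof}

\subsection{The deformation principle}

\begin{theorem}\label{thm:principle}
Let $Z$ be a smooth motive over a connected complex variety $S$, and let $a,b\in S(\C)$.
Under Assumption \ref{ass}, if $Z_a=0$ then $Z_b=0$.
\end{theorem}

\begin{proof}
Joining $a$ to $b$ by a chain of curves, we may assume that $S$ is a smooth connected curve.
Fix $\omega$, and put $\Omega=\{s\in S(\C):\omega(Z_s)=0\}$.
By Lemma \ref{lem:enough}, it is enough to derive a contradiction from $a\in\Omega$ and $b\notin\Omega$.

Let $D\subset S$ be a reduced divisor of large degree $m$, and let $s\notin D$.
On the completion of $S$, the divisor $D$ is linearly equivalent to a reduced divisor $D'\subset S\setminus D$ containing $s$.
The pencil spanned by $D$ and $D'$ gives a finite \'etale map $p\colon S'\to U$ having $D$ and $D'$ as fibres, with $S'\subset S$ and $U\subset\A^1$ open.

If $\Omega$ is infinite, take $D\subset\Omega$ and $s=b$.
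Then $\omega$ kills the stalk of $p_*Z$ under $D$, but not the one under $D'$.
This contradicts Proposition \ref{prop:transport}.

If $\Omega$ is finite, take $D$ disjoint from $\Omega$ and $s=a$.
Let $q\colon U'\to U$ parametrize the orderings of the fibres of $p$, with its maps $p_1,\dots,p_m$ to $S'$.
Then $\omega$ kills the stalk of $q_*(\bigotimes_i p_i^*Z)$ under $D'$, but not the one under $D$.
This is again a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\cX\to S$ be smooth and projective, with $S$ a connected complex variety, and let $a,b\in S(\C)$.
Under Assumption \ref{ass}, if $h(\cX_a)$ is finite-dimensional, then so is $h(\cX_b)$.
\end{theorem}

\begin{proof}
Let $m_+$ and $m_-$ be the dimensions of the even and odd cohomology of the fibres.
Let $\mathbf{S}$ be the Schur functor of the rectangle with $m_++1$ rows and $m_-+1$ columns.
It kills $h(\cX_a)$.
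Applying Theorem \ref{thm:principle} to $\mathbf{S}\,h(\cX/S)$, we see that it kills $M=h(\cX_b)$.

Let $\omega$ be a fibre functor, and let $(n_+|n_-)$ be the superdimension of $\omega(M)$.
As $\mathbf{S}\,\omega(M)=0$, we have $n_+\leq m_+$ or $n_-\leq m_-$.
Since $n_+-n_-=m_+-m_-$, both inequalities hold.

Let $\varpi\in\End(M)$ be a rational cycle representing the projector onto the even cohomology.
For all $j\geq1$, the supertraces of $\omega(\varpi)^j$ and of $(1-\omega(\varpi))^j$ are $m_+$ and $-m_-$.
So the eigenvalue $1$ has multiplicity at least $m_+$ on the even part of $\omega(M)$, and the eigenvalue $0$ has multiplicity at least $m_-$ on the odd part.
Hence $\omega(\varpi)$ is unipotent on the even part and nilpotent on the odd part.

By Lemma \ref{lem:enough}, $\varpi(1-\varpi)$ is nilpotent.
So some rational polynomial in $\varpi$ is an idempotent congruent to $\varpi$ modulo $\varpi(1-\varpi)$.
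It gives a decomposition $M=M^+\oplus M^-$, where $\omega(M^+)$ has superdimension $(m_+|0)$ and $\omega(M^-)$ has superdimension $(0|m_-)$ for every $\omega$.
By Lemma \ref{lem:enough} again, $\bigwedge^{m_++1}M^+=0$ and $\Sym^{m_-+1}M^-=0$.
\end{proof}

\section{Hyper-K\"ahler manifolds}\label{sec:HK}

\subsection{The known deformation types}

\begin{recollection}\label{rec:HK}
Two deformation equivalent projective hyper-K\"ahler manifolds with $b_2>6$ are linked by a finite chain of birational maps and of polarized families over connected varieties \cite{Flo22}.
Birational projective hyper-K\"ahler manifolds have isomorphic Chow motives \cite{Rie14}.
\end{recollection}

\begin{corollary}\label{cor:HK}
Under Assumption \ref{ass}, every projective hyper-K\"ahler manifold of type $\mathrm{K3}^{[n]}$, $\mathrm{Kum}^n$, $\mathrm{OG6}$ or $\mathrm{OG10}$ has a finite-dimensional Chow motive.
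In particular, it has a Chow--K\"unneth decomposition, and its homologically trivial self-correspondences are nilpotent.
\end{corollary}

\begin{proof}
All four types have $b_2>6$.
By Theorem \ref{thm:main} and Recollection \ref{rec:HK}, one finite-dimensional example of each type is enough.
The Chow motives of Hilbert schemes of points \cite{dCM02}, of generalized Kummer varieties \cite{FTV19}, and of O'Grady's sixfolds \cite{Flo23} and tenfolds \cite{FFZ21} lie in the tensor category generated by the motive of the underlying surface.
Take this surface to be an abelian surface or a Kummer surface.
\end{proof}

\appendix

\section{The proof of Proposition \ref{prop:automorphic}}\label{app}

\subsection{Automorphic forms}

In this paragraph $U$ and $\fn$ are defined over a finite field $\kappa$ with $q$ elements.
We identify $\Lambda$ with $\C$.
For a lisse Weil sheaf $\sigma$ on $U$ and $D\in\Sigma^N(\kappa)$, let $\lambda_\sigma(D)$ be the trace of Frobenius on $\sigma^{(N)}_D$.

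\begin{recollection}[\cite{Laf02}]\label{rec:Laf}
Cuspidal automorphic representations of $\GL_m$ unramified on $U$ correspond to irreducible lisse Weil sheaves of rank $m$ on $U$.
The correspondence respects conductors.
If the conductor divides $\fn$, the representation has a vector of level $\fn$ \cite{JPSS81}.
Conversely, if it has such a vector, the conductor divides $m\fn$, by the local functional equation of \cite{GJ72}.

By the spectral decomposition \cite{MW89,MW95}, $L^2(\Bun(\kappa))$ is therefore a direct integral of eigenspaces for the Hecke operators on $U$.
Each eigenspace is attached to a sum $\sigma$, of total rank $n$, of irreducible Weil sheaves whose conductors divide $n\fn$.
\end{recollection}

\begin{recollection}[\cite{Lau87,FGKV98,FGV02}]\label{rec:Laumon}
Let $V$ be lisse on $U$.
Laumon's sheaf $\mathrm{Lau}^M$ for $V^\vee$ lives on the stack of torsion sheaves of length $M$ on $U$.
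It is the $S_M$-invariant part of the direct image of $(V^\vee)^{\boxtimes M}$ from the stack of torsion sheaves with a full flag.
Consider the Hecke operators
\[
T_Df(E)=\sum_{\mathrm{div}(E/E')=D}f(E'),\qquad
A_Mf(E)=\sum_{\mathrm{length}(E/E')=M}\tr(\mathrm{Fr},\mathrm{Lau}^M_{E/E'})\,f(E').
\]
We normalize the Langlands correspondence so that $T_D$ acts on the eigenspace of $\sigma$ by $\lambda_\sigma(D)$.
Then $A_M$ acts on it by the coefficient $c_M(\sigma)$ of $u^M$ in $L(U,\sigma\otimes V^\vee,u)$.
\end{recollection}

\begin{lemma}\label{lem:functions}
Let $V$ be tame and geometrically irreducible of rank $n$.
There is an integer $M$, depending only on $n$ and $\deg\fn$, with the following properties.
\begin{enumerate}
\item For all $D,D'\in\Sigma^N(\kappa)$, we have $\lambda_V(D')\,T_DA_M=\lambda_V(D)\,T_{D'}A_M$.
\item Given $D'$, after a finite extension of $\kappa$ there are $E\in\Bun^c(\kappa)$ and $E_0\in\Bun^{c+N+M}(\kappa)$ with $\lambda_V(D')\,(T_{D'}A_M\delta_{E_0})(E)\neq0$.
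The trivialization of $E_0$ along $\fn$ can be prescribed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be as in Recollection \ref{rec:Laf}.
Suppose first that $\sigma$ is not geometrically isomorphic to $V$.
Then $\sigma\otimes V^\vee$ has compactly supported cohomology only in degree $1$.
By the Grothendieck--Ogg--Shafarevich formula, its $L$-function is a polynomial whose degree is bounded in terms of $n$ and $\deg\fn$.
Take $M$ larger than this bound, so that $c_M(\sigma)=0$.
In the remaining case, $\sigma$ is a constant twist of $V$, so $\lambda_\sigma$ is proportional to $\lambda_V$ on $\Sigma^N(\kappa)$.
This proves (1).

For (2), note that $\End V$ is pure of weight $0$.
Its $L$-function is the quotient by $1-qu$ of a polynomial whose inverse roots have absolute value at most $q^{1/2}$.
So $c_M(V)\neq0$ over all large extensions of $\kappa$.
Also $\lambda_V(D')\neq0$ over infinitely many of them.

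Over such an extension, let $f\neq0$ be a cusp form of level $\fn$ attached to $V$.
It exists because $V$ is tame.
Suppose that $E=E_1\oplus E_2$ with $E_1,E_2\neq0$ and $\mathrm{Ext}^1(E_2,E_1(-\fn))=0$.
Then $f(E)$ equals a constant term of $f$, so it vanishes.
Since $f$ has a central character, it follows that $f(E)\neq0$ for some $E\in\Bun^c(\kappa)$.
Then $T_{D'}A_Mf(E)\neq0$, and this gives $E_0$.
Finally, changing all trivializations by an element of $\GL_n(\cO_\fn)$ commutes with the Hecke operators.
\end{proof}

\subsection{From functions to motives}

\begin{proof}[Proof of Proposition \ref{prop:automorphic}]
\emph{Step 1: spreading out.}
Choose $D'\in\Sigma^N(K)$.
The data $f$, $\fn$ and $D'$ descend to a finitely generated field $K_0\subset K$.
After enlarging $K_0$, the group $\pi_1(U_{K_0})$ preserves the $V$-isotypic part $V\otimes H$ of the geometrically semisimple sheaf $R^wf_*\Lambda$.
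It acts on $\P(H)$ through the Galois group of $K_0$.
An open subgroup of the image lifts to $\mathrm{SL}(H)$.
Enlarging $K_0$ again and dividing by this lift, we get a model of $V$ over $K_0$.

Spread everything out over an integral scheme $S_0$ of finite type over $\mathbb{Z}[1/\ell]$ with function field $K_0$.
After shrinking $S_0$, the sheaf $V$ is tame and geometrically irreducible on every fibre.
Fix $M$ as in Lemma \ref{lem:functions}.
There are finitely many splitting types in $\Bun^{c+N+M}$.
Hence a single $E_0$, defined over $S_0$, satisfies Lemma \ref{lem:functions}(2) at a Zariski dense set of closed points.

\emph{Step 2: a constituent.}
Let $\nu\colon\mathcal{H}\to\Bun^{c+N}$ be the stack of maps $E_0\to E'$ which are compatible with the trivializations and have cokernel of length $M$.
Put $\mathcal{F}=\pi_*\rho^*\nu_!\mathrm{Lau}^M$, a complex on $\Sigma^N\times B$.
After shrinking $S_0$, its trace function is
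\[
(D,E)\longmapsto|\mathrm{Aut}\,E_0|\,(T_DA_M\delta_{E_0})(E).
\]
By Lemma \ref{lem:functions} and Chebotarev's theorem, we have
\[
\bigl[V^{(N)}_{D'}\otimes\mathcal{F}\bigr]=\bigl[V^{(N)}\boxtimes\mathcal{F}|_{\{D'\}\times B}\bigr]\neq0
\]
in the Grothendieck group of constructible sheaves on $(\Sigma^N\times B)_{K_0}$.
This group is free on the simple perverse sheaves.
As $V^{(N)}[N]$ is geometrically simple, every geometric constituent of the complex on the right has the form $V^{(N)}[N]\boxtimes G$.
Hence $\mathcal{F}_K$ has a perverse constituent of this form.

\emph{Step 3: purity.}
We now work over $K$.
The sheaf $V^\vee$ is a summand of a shift of $\cR f_*\one$.
Let $\cZ\to\Bun_K^{c+N}$ parametrize a point of $\mathcal{H}$, a full flag on $E'/E_0$, and a point of $\cY$ above the support of each graded piece.
Then $\mathcal{F}_K$ is a summand of a shift of $\cR\pi_*\rho^*\cG'$, where $\cG'$ is the $!$-pushforward of $\one$ from $\cZ$.

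Each component of $\Bun^{c+N}_K$ is the quotient of a variety by a general linear group.
We use equivariant completion, the equivariant Chow lemma, equivariant resolution and induction on the dimension.
They show that $\cG'$ lies in the triangulated subcategory generated by motives $\cG=h(\cZ'/\Bun_K^{c+N})$, with $\cZ'$ smooth over $K$ and projective over $\Bun_K^{c+N}$.
For one of these, $\cR\pi_*\rho^*\cG$ has a constituent $V^{(N)}[N]\boxtimes G$.
Since $\rho$ is smooth, (1) holds.
Then (2) follows from the decomposition theorem.

\emph{Step 4: integrality.}
Every bundle on $\P^1_K$ extends to $\P^1_R$.
So any $K$-point of the support of $G$ becomes integral after translation by a $K$-point of the group which changes the trivialization along $\fn$ and the basis of $H^0(E(c))$.
The maps $\rho$ and $\pi$ are equivariant for this group.
Translating $\cG$ and $G$ therefore gives (3) and preserves (1) and (2).
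\end{proof}

\end{document}
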